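# The price of an unknown design covariance in sparse regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $k$-sparse linear regression with a Gaussian design whose covariance $\Sigma$ is well conditioned but otherwise arbitrary and unknown. When $p\gg n$, the matrix $\Sigma^{-1}$ cannot be estimated in operator norm. We show that one can nevertheless learn a bounded matrix that inverts the population covariance on all sparse blocks. This reduces the regression to a Gaussian sequence model with a small bias, and has three consequences.

1. Confidence intervals of parametric length are valid for all but $o(k)$ coordinates whenever $k=o(n/\log^2p)$, with no assumption on $\Sigma^{-1}$.
2. For $k\le p^{1/2-\zeta}$ we find the minimax $\ell_q$ estimation rate for every $q\ge2$. Under the planted clique conjecture we also find the best polynomial-time exponent. The two differ polynomially when $2<q<\infty$ and $\sqrt n\ll k\ll n$.
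3. The conjecture of Carpentier and Verzelen on sparsity testing is false. We find the correct rate when $p\gg n^{3/2}$. Under a bipartite planted clique conjecture, their conjectured rate is correct in that range for polynomial-time tests.

## 1. Introduction

We observe $Y=X\theta+\sigma\varepsilon$, where $\varepsilon\sim N(0,I_n)$ and $X$ has independent rows $x_i\sim N(0,\Sigma)$ in $\mathbb R^p$, with $p\ge n$. Both $\sigma>0$ and $\Sigma$ are unknown. We assume only that
$$\Sigma\in\mathcal U=\{\Sigma:\eta^{-1}I\preceq\Sigma\preceq\eta I\}$$
for a known constant $\eta>1$. This is the "general setting" of Carpentier and Verzelen [CV21].

**Notation.** Put $L=\log p$, and let $B_k$ be the set of $k$-sparse vectors. We write $\|\cdot\|$ for the Euclidean or operator norm, and $\|v\|_{(s)}$ for the Euclidean norm of the $s$ largest entries of $v$ in absolute value.

Constants $c,C$ depend only on $\eta$ and on fixed exponents such as $\zeta\in(0,1/2)$, and $n$ is assumed large. "Whp" means with probability $1-o(1)$ as $n\to\infty$, uniformly in the parameters. Two laws are *close* if their total variation distance is $o(1)$. Algorithms may use real arithmetic, standard linear algebra and Gaussian sampling; see [MW] on discretization.

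### 1.1 What was known

**Debiasing.** The debiased Lasso [ZZ, GBRD, JM14] gives confidence intervals of length $O(\sigma/\sqrt n)$ when $k=o(\sqrt n/L)$. Over $\mathcal U$, its bias is bounded by $C\sigma kL/n$ in each coordinate [JM14]. Cai and Guo [CG] proved that this term is unavoidable for a prescribed coordinate.

Results beyond $k\approx\sqrt n$ use information about $\Sigma$, such as knowledge of it or sparsity of its inverse [JM18]. In particular, Javanmard and Montanari [JM13] obtain negligible bias for all but $o(k)$ coordinates when $kL^2=o(n)$. They assume an estimator of $\Sigma^{-1}$ with error $o(L^{-1/2})$ in the $\ell_\infty\to\ell_\infty$ norm.

**Estimation.** Interpolating between the $\ell_2$ bound for the Lasso and the $\ell_\infty$ bound for its debiased version gives, for $q\ge2$, an $\ell_q$ error of order $\sigma$ times
$$k^{1/q}\sqrt{L/n}+(kL/n)^{1-1/q}.\tag{1}$$
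I know of no better bound over $\mathcal U$.

**Sparsity testing.** Consider testing $\theta\in B_k$ against the alternative $\theta\in B_{k+\Delta}$, $\operatorname{dist}(\theta,B_k)\ge\sigma\rho$. Let $\rho_*(k,\Delta)$ be the infimum of the $\rho$ for which some test has worst-case error probabilities, over $\theta,\Sigma,\sigma$, summing to at most $0.05$. For $p\ge2n$ and $\sqrt p<k\le cn/L$, Theorem 1 and Corollary 1 of [CV21] give
$$\rho_*^2\ge c\,\frac{\Delta\log^2(1+\sqrt{k/\Delta})}{nL},\qquad\qquad \rho_*^2\le C\frac{\Delta L}{n}\quad\text{if }\Delta\le cn/L.\tag{2}$$
For $\Delta\ge k$ they prove $k/(nL)\lesssim\rho_*^2\lesssim kL/n$. They conjecture that $\rho_*^2\asymp kL/n$ throughout this regime.

**Computation.** Evidence of hardness for sparse regression with Gaussian design is known for ill-conditioned $\Sigma$ [KKMR, BDT]. For well-conditioned $\Sigma$, Xie and Huang [XH] give a low-degree bound and a reduction from sparse CCA for testing linear functionals. Their inefficient test, which beats that barrier, requires a sparse spiked covariance.

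### 1.2 New results

**Theorem 1 (learning an inverse).** From $x_1,\dots,x_n$ one can construct a matrix $M$ with $\|M\|\le\eta$ such that, for every $\Sigma\in\mathcal U$, with probability at least $1-2/p$:

- $|u^\top(M\Sigma-I)v|\le C\sqrt{sL/n}$ for all $s$ and all $s$-sparse unit vectors $u,v$;
- $(M\Sigma M^\top)_{jj}\le(\Sigma^{-1})_{jj}+C\sqrt{L/n}$ for all $j$.

A matrix of norm at most $\eta$ that satisfies the first bound for $s=1$ can be computed in polynomial time.

The theorem concerns the population covariance, so $M$ can be applied to fresh data. We use three independent samples of size $n$. Splitting one sample instead changes only constants, and the first two parts may be any fixed fraction of the data.

The first sample gives $\hat\theta\in B_k$, the square-root Lasso truncated to its $k$ largest entries. We use the following standard fact ([BCW, SZ, RWY]; see also [CV21, Lemma 1]). If $kL\le cn$ and $\theta\in B_k$, then whp
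$$\|\hat\theta-\theta\|^2\le C\sigma^2kL/n.\tag{3}$$
The second sample gives $M$. From the third sample $(X,Y)$ we compute
$$R=Y-X\hat\theta,\qquad \hat\tau=\frac{\|R\|}{\sqrt n},\qquad \theta^d=\hat\theta+\frac{MX^\top R}{n},\qquad \hat V_j=\frac{\|\Pi XM^\top e_j\|^2}{n-1},$$
where $\Pi$ is the projection onto $R^\perp$.

**Theorem 2 (reduction to a sequence model).** Let $kL\le cn$ and $\theta\in B_k$. There is a $\sigma$-field $\mathcal F$, for which $\hat\tau$ and the $\hat V_j$ are measurable, such that
$$\theta^d\mid\mathcal F\ \sim\ N(\theta+b,\ \hat\tau^2V/n),\qquad\|V\|\le\eta^3.$$
Whp, for all $s$,
$$\|b\|_{(s)}\le C\sigma\sqrt{\frac{kL}n}\ \min\Big\{1,\sqrt{\frac{(k+s)L}n}\Big\}.\tag{4}$$
The intervals $I_j=\theta^d_j\pm\Phi^{-1}(0.975)\,\hat\tau(\hat V_j/n)^{1/2}$ satisfy, for every nonempty $A\subset[p]$,
$$\frac1{|A|}\sum_{j\in A}\big|\mathbb P(\theta_j\in I_j)-0.95\big|\le C\sqrt{\frac{kL^2}{n}\Big(1+\frac k{|A|}\Big)}+o(1).\tag{5}$$
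If $kL=o(n)$, then whp $\hat\tau^2\hat V_j\le(1+o(1))\sigma^2(\Sigma^{-1})_{jj}$ for all $j$.

By (4), the $k$ largest biases *together* have norm $O(\sigma kL/n)$, the size that is unavoidable for a single coordinate.

For $|A|=1$, bound (5) recovers the classical condition $k=o(\sqrt n/L)$. Applied to the set of worst coordinates, it shows that all but $o(k)$ intervals have asymptotically correct coverage when $kL^2=o(n)$. Their variance is asymptotically no larger than that of debiasing with $\Sigma^{-1}$ itself. For Gaussian designs, this removes the assumption on $\Sigma^{-1}$ in [JM13].

Let $\mathcal R_q$ be the infimum of the $\rho$ for which some estimator $\tilde\theta$ satisfies $\mathbb P(\|\tilde\theta-\theta\|_q\le\sigma\rho)\ge0.9$ for all $\theta\in B_k$, $\Sigma\in\mathcal U$ and $\sigma>0$.

We use two hardness conjectures; see [BB]. Each says that no randomized polynomial-time test has error probabilities summing to at most $1/2$ along an infinite sequence of sizes, for any fixed $\epsilon>0$.

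- **PC:** detecting a planted clique of size at most $N^{1/2-\epsilon}$ in $G(N,1/2)$.
- **BPC:** detecting a planted $s\times\kappa$ biclique in a random $m\times N$ bipartite graph of density $1/2$. Here $m,N$ are polynomially related, $s\le m^{1/2-\epsilon}$ and $\kappa\le N^{1/2-\epsilon}$.

**Theorem 3 (estimation).** Let $2\le q\le\infty$, $kL\le cn$ and $k\le p^{1/2-\zeta}$.

(a) $\mathcal R_q\asymp k^{1/q}\sqrt{L/n}+kL/n$.

(b) The rate (1) is attained in polynomial time.

(c) Assume PC. Let $k=\lfloor n^\alpha\rfloor$ and $p=\lfloor n^{\alpha'}\rfloor$, with $1/2<\alpha<1$ and $\alpha'>2\alpha$. Then for no $\epsilon>0$ does a polynomial-time estimator attain the rate $n^{-\epsilon}(k/n)^{1-1/q}$.

For example, take $q=4$ and $k=n^{2/3}$. Up to factors $n^{o(1)}$, the minimax error is $n^{-1/3}$ and the best polynomial-time error is $n^{-1/4}$. Our construction of $M$ takes exponential time. The proof of (a), together with (c), shows that under PC the guarantees of Theorems 1 and 2 cannot be achieved in polynomial time.

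**Theorem 4 (sparsity testing).** Let $p\ge2n$ and $p^{1/2+\zeta}\le k\le n^{1-\zeta}$. Define
$$\psi(\Delta)=\begin{cases}\Delta\log^2(ek/\Delta)/L,&\Delta\le k,\\ \sqrt{k\Delta}/L,&k\le\Delta\le kL^4,\\ kL,&\Delta\ge kL^4.\end{cases}$$

(a) $\rho_*^2\le C\psi(\Delta)/n$ for all $1\le\Delta\le p-k$.

(b) $\rho_*^2\ge c\psi(\Delta)/n$ for $\Delta\le8k$. If $n\le p^{2/3-\zeta}$, this holds for all $\Delta$.

(c) Assume BPC, $k\sqrt n\le p^{1-\zeta}$ and $\Delta\ge k$. Then polynomial-time tests need $\rho^2\ge ckL/n$.

Thus the conjecture of [CV21] fails by a factor $\log^2p$ at $\Delta\asymp k$. For $n\le p^{2/3-\zeta}$, it holds exactly when $\Delta\gtrsim k\log^4p$. I do not determine $\rho_*$ when $\Delta\gg k$ and $p\le n^{3/2+o(1)}$, or when $k=n^{1-o(1)}$ or $k=p^{1/2+o(1)}$.

## 2. Proof of Theorem 1

The proof combines Blackwell's approachability argument [Bl], in the exponential-weights form used for multivalid prediction in [GJNPR], with online-to-batch averaging.

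Let $\mathcal M=\{M:\|M\|\le\eta\}$. Consider finitely many payoffs $f_i(M,x)$, each of one of the forms
$$u^\top(Mxx^\top-I)v\quad(\|u\|=\|v\|=1),\qquad\qquad (Mx)_j^2-M_{jj}.$$
Let $\bar f_i(M,\Sigma)$ be the mean under $x\sim N(0,\Sigma)$. It is convex in $M$ and affine in $\Sigma$, and $\bar f_i(\Sigma^{-1},\Sigma)=0$.

The sets $\mathcal M$ and $\mathcal U$ are convex and compact. For any weights $a_i\ge0$, the minimax theorem therefore gives
$$\min_{M\in\mathcal M}\max_{\Sigma'\in\mathcal U}\sum_ia_i\bar f_i(M,\Sigma')=\max_{\Sigma'\in\mathcal U}\min_{M\in\mathcal M}\sum_ia_i\bar f_i(M,\Sigma')\le0.\tag{6}$$
So any one weighted combination of the constraints can be met without knowing $\Sigma$.

We have $|f_i(M,x)|\le\eta^3(1+g^2+g'^2)$ for two possibly correlated standard normals $g,g'$. Hence there are $\lambda_0,C_0>0$, depending only on $\eta$, such that
$$\mathbb Ee^{\lambda f_i(M,x)}\le1+\lambda\bar f_i(M,\Sigma)+C_0\lambda^2\qquad(|\lambda|\le\lambda_0,\ M\in\mathcal M).\tag{7}$$

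Fix $\pi_i>0$ with $\sum_i\pi_i\le1$, and put $\ell_i=\log(p/\pi_i)$. We construct $M\in\mathcal M$ such that, with probability at least $1-2/p$,
$$\bar f_i(M,\Sigma)\le C\sqrt{\ell_i/n}\quad\text{for all }i.\tag{8}$$
This is trivial when $\ell_i>n$, so discard those payoffs. Put $\lambda_i=\lambda_0\sqrt{\ell_i/n}$ and $w_{i,0}=\pi_i$.

At step $t$, let $M_t$ be the minimizer in (6) of least Frobenius norm, for the weights $a_i=w_{i,t-1}\lambda_i/(1+C_0\lambda_i^2)$. Then read $x_t$ and set
$$w_{i,t}=w_{i,t-1}\,\frac{\exp(\lambda_if_i(M_t,x_t))}{1+C_0\lambda_i^2}.$$
By (6) and (7), $\sum_iw_{i,t}$ is a supermartingale. So $\sum_iw_{i,n}\le p$ with probability at least $1-1/p$, and then
$$\lambda_i\sum_tf_i(M_t,x_t)\le\ell_i+C_0n\lambda_i^2\quad\text{for all }i.$$

Inequality (7) also gives $\mathbb Ee^{\lambda_i(\bar f_i-f_i)}\le e^{C_0\lambda_i^2}$ at each step, conditionally on the past. By Markov's inequality and a union bound, with probability at least $1-1/p$,
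$$\lambda_i\sum_t\big(\bar f_i(M_t,\Sigma)-f_i(M_t,x_t)\big)\le\ell_i+C_0n\lambda_i^2\quad\text{for all }i.$$
Adding the two bounds and using convexity proves (8) for $M=n^{-1}\sum_tM_t$.

Now choose the payoffs. For each $s$ and each support of size $s$, take a $1/4$-net of its unit sphere with at most $9^s$ points. Use every pair $(u,v)$ of net points of level $s$, with weight $2^{-s-1}(9p)^{-2s}$. The norm of a matrix is at most twice the maximum of its bilinear form over two such nets. This gives the first claim.

Give each payoff of the second form the weight $1/(2p)$. Put $Q_j=(M\Sigma M^\top)_{jj}$. By Cauchy–Schwarz, $M_{jj}\le\sqrt{Q_j(\Sigma^{-1})_{jj}}$. So (8) gives
$$Q_j\le\tfrac12\big(Q_j+(\Sigma^{-1})_{jj}\big)+C\sqrt{L/n},$$
which is the second claim.

For the polynomial-time version, use only the $2p^2$ pairs $(\pm e_i,e_j)$, with equal weights. The weighted payoff has the form $\operatorname{tr}(A^\top(M\Sigma'-I))$. If $A=PDQ^\top$ is a singular value decomposition, take $M_t=-\eta PQ^\top$. For every $\Sigma'\in\mathcal U$, the payoff is then
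$$-\eta\operatorname{tr}(QDQ^\top\Sigma')-\operatorname{tr}A\le-\operatorname{tr}D-\operatorname{tr}A\le0,$$
which is all that the argument used. ∎

## 3. Proof of Theorem 2 and the upper bounds in Theorem 3

**Proof of Theorem 2.** For now let $\theta$ be arbitrary, and condition on the first two samples. Put $h=\theta-\hat\theta$ and $\tau^2=\sigma^2+h^\top\Sigma h$. Gaussian regression of $X$ on $R$ gives
$$X=R(\Sigma h)^\top/\tau^2+X'.$$
Here $X'$ is independent of $R$, and its rows have covariance $\Sigma'=\Sigma-\Sigma hh^\top\Sigma/\tau^2$. Note that $(\sigma^2/\tau^2)\Sigma\preceq\Sigma'\preceq\Sigma$.

Given $R$, the vector $X'^\top R\sim N(0,\|R\|^2\Sigma')$ is independent of $\Pi X'=\Pi X$. Let $\mathcal F$ be generated by the first two samples, $R$ and $\Pi X$. Then $\theta^d$ has the stated conditional law, with
$$b=(M\Sigma-I)h+(\hat\tau^2/\tau^2-1)M\Sigma h,\qquad V=M\Sigma'M^\top.\tag{9}$$

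We have $n\hat\tau^2\sim\tau^2\chi^2_n$ and $(n-1)\hat V_j\sim V_{jj}\chi^2_{n-1}$. So whp
$$|\hat\tau^2/\tau^2-1|+\max_j|\hat V_j-V_{jj}|\le C\sqrt{L/n}.\tag{10}$$
Theorem 1 and $\|M\Sigma\|\le\eta^2$ now give, whp,
$$\|b\|_{(s)}\le C\|h\|\min\big\{1,\sqrt{(\|h\|_0+s)L/n}\big\}\quad\text{for all }s.\tag{11}$$

Now let $\theta\in B_k$. Then (3) and (11) give (4). Also $\sigma^2\le\tau^2\le\sigma^2(1+CkL/n)$. The bound on $\hat\tau^2\hat V_j$ follows from this, (10) and Theorem 1.

By Cauchy–Schwarz, $V_{jj}\ge(\sigma^2/\tau^2)(M\Sigma)_{jj}^2/\Sigma_{jj}\ge c$. On the event where all these bounds hold, the conditional coverage of $I_j$ therefore differs from $0.95$ by at most $C(\sqrt n|b_j|/\sigma+\sqrt{L/n})$. Average over $A$ and use $\sum_{j\in A}|b_j|\le\sqrt{|A|}\,\|b\|_{(|A|)}$ to obtain (5). ∎

**Upper bounds in Theorem 3.** Let $\tilde\theta$ be $\theta^d$ soft-thresholded at $\lambda=C_1\hat\tau\sqrt{L/n}$. For large $C_1$, whp $\|\theta^d-\theta-b\|_\infty\le\lambda/2$. On this event
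$$|\tilde\theta_j-\theta_j|\le2\lambda\mathbf 1\{\theta_j\ne0\}+(|b_j|-\lambda/2)_+.\tag{12}$$
By (4), the $k$-th largest $|b_j|$ is at most $\|b\|_{(k)}/\sqrt k\le\lambda/2$. Hence $\|\tilde\theta-\theta\|_q\le2\lambda k^{1/q}+\|b\|_{(k)}$, which is the upper bound in (a).

With the polynomial-time $M$, (9) gives $\|b\|_\infty\le C\sqrt{L/n}\,\|h\|_1\le C\sigma kL/n$ and $\|b\|\le C\sigma\sqrt{kL/n}$. Thus
$$\|b\|_q\le\|b\|_\infty^{1-2/q}\|b\|^{2/q}\le C\sigma(kL/n)^{1-1/q},$$
and (12) proves (b). ∎

## 4. Proof of Theorem 4(a)

If $\Delta\le kp^{-\zeta/6}$, then $\psi(\Delta)\asymp\Delta L$ and (2) applies. So assume $\Delta>kp^{-\zeta/6}$. We reject when any of three tests rejects. In this section $\tilde O$ hides powers of $L$. Note that $k/n\le n^{-\zeta}\le p^{-\zeta/2}$.

### Test 1: the size of the residual

As in [Di, CV21], let
$$U=\frac1{n(n-1)}\sum_{i\ne j}R_iR_j\langle x_i,x_j\rangle.$$
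Given $\hat\theta$, its mean is $\|\Sigma h\|^2$. The variance formula for U-statistics and Gaussian moment bounds give $\operatorname{Var}U\le C\tau^4(1/n+p/n^2)$. Since $\sqrt p=o(k)$, whp
$$U/\hat\tau^2=(1+o(1))\|\Sigma h\|^2/\tau^2+o(k/n).$$

Test 1 rejects if $U/\hat\tau^2>C_1kL/n$, with $C_1$ large. By (3), it accepts whp under the null. It rejects whp if $\|h\|^2>C_2\sigma^2kL/n$, for a suitable $C_2$. Since $\|h\|\ge\operatorname{dist}(\theta,B_k)$, this test alone settles the case $\Delta\ge kL^4$.

From now on let $\Delta\le kL^4$, and condition on a pilot $\hat\theta$ with $\|h\|^2\le C_2\sigma^2kL/n$. Then $\|h\|_0\le K:=\lceil3kL^4\rceil$, and whp $\hat\tau\asymp\sigma$.

### Standardization

Put $D=2\eta^3$. With fresh standard normals $N_j$, define
$$Z_j=D^{-1/2}\Big(\sqrt n\,\theta^d_j/\hat\tau+(D-\hat V_j)_+^{1/2}N_j\Big),\qquad a=\frac{\sqrt n\,\theta}{\hat\tau\sqrt D},\qquad \beta=\frac{\sqrt n\,b}{\hat\tau\sqrt D}.$$
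Condition on $\mathcal F$, on the event where (10) and (11) hold. Then $Z$ is Gaussian with mean $m=a+\beta$ and covariance at most $2I$. Its coordinates have variances $1+\epsilon_j$, with $|\epsilon_j|\le C\sqrt{L/n}$.

Let $T$ be the union of the support of $a$ and the $K$ largest coordinates of $\beta$. Then $|T|\le2K$, and (11) gives
$$\|\beta\|^2\le CkL,\qquad\|\beta_T\|^2=\tilde O(kp^{-\zeta/2}),\qquad\max_{j\notin T}\beta_j^2=\tilde O(p^{-\zeta/2}).\tag{13}$$
Put $k_1=kp^{-\zeta/5}$, and let $a_{(1)}\ge a_{(2)}\ge\cdots$ be the sorted values $|a_j|$.

### Test 2: smoothed counts

We use Fourier statistics in the spirit of [Jin, CV19]. The dense part of $\beta$ need not be small in $\ell_2$, so we choose functions that vanish to fourth order at $0$.

Put $\omega=\sqrt{\zeta L}$ and $\operatorname{sinc}t=\sin t/t$. For integers $1\le J\le L$, let
$$r_J=4J/\omega,\qquad F_J(t)=\big(1-\operatorname{sinc}^{2J}(t/r_J)\big)^2\in[0,1].$$
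Since $\operatorname{sinc}$ is the characteristic function of the uniform law on $[-1,1]$, we can write $F_J(t)=\int\cos(\xi t)\,d\nu_J(\xi)$. Here $\nu_J$ is a signed measure on $[-\omega,\omega]$ of total variation at most $4$.

It follows that $|F_J^{(l)}|\le4\omega^l$. As $F_J$ is even and $F_J(0)=F_J''(0)=0$, also $F_J(t)\le\omega^4t^4$ and $|F_J''(t)|\le2\omega^4t^2$.

Define
$$S_J=\sum_j\int e^{\xi^2/2}\cos(\xi Z_j)\,d\nu_J(\xi).$$
Its conditional mean is
$$\sum_j\int e^{-\epsilon_j\xi^2/2}\cos(\xi m_j)\,d\nu_J(\xi)=\sum_j\Big(F_J(m_j)+\tfrac12\epsilon_jF_J''(m_j)+O(\epsilon_j^2\omega^4)\Big).$$
We bound the error terms using (13), treating $T$ and its complement separately:

- $\sum_j\epsilon_j^2\omega^4=\tilde O(p/n)=\tilde O(kp^{-2\zeta})$.
- $\sum_j|\epsilon_jF_J''(m_j)|\le C\sqrt{L/n}\,(K\omega^2+\omega^4\|\beta\|^2)=\tilde O(k/\sqrt n)$.
- $\sum_{j\in T}|F_J(m_j)-F_J(a_j)|\le4\omega\sqrt{2K}\,\|\beta_T\|=\tilde O(kp^{-\zeta/4})$.
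- $\sum_{j\notin T}F_J(m_j)\le\omega^4\sum_{j\notin T}\beta_j^4=\tilde O(kp^{-\zeta/2})$.

The Gaussian Poincaré inequality gives $\operatorname{Var}S_J\le32p\,\omega^2e^{\omega^2}=\tilde O(k^2p^{-\zeta})$. By Chebyshev's inequality and a union bound, whp
$$\Big|S_J-\sum_jF_J(a_j)\Big|\le k_1\quad\text{for all }J.$$
Test 2 rejects if $S_J>k+k_1$ for some $J$. It accepts whp under the null.

Suppose it accepts, so that $\sum_jF_J(a_j)\le k+2k_1$ for all $J$. Since $F_J(t)\ge1-2\cdot4^{-J}$ for $|t|\ge2r_J$,
$$\#\{j:|a_j|\ge2r_J\}\le k+4^{1-J}k+4k_1.$$
Taking $J=2+\lceil\log_4(k/i)\rceil$ yields
$$a_{(k+i)}\le2r_J\le C\log(ek/i)/\sqrt L\qquad(8k_1<i\le k).\tag{14}$$

In particular, $a_{(2k)}\le4r_1$. On $[-4r_1,4r_1]$ we have $F_1(t)\ge cL^2t^4$, so $\sum_{i>k}a_{(k+i)}^4\le Ck/L^2$. At most $\Delta$ of these terms are nonzero, and none is if $\Delta\le k$. By Cauchy–Schwarz,
$$\sum_{i>k}a_{(k+i)}^2\le C\,\mathbf 1\{\Delta>k\}\,\sqrt{k\Delta}/L.\tag{15}$$

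### Test 3: a few large extra entries

Let $\tilde a$ be $Z$ soft-thresholded at $\lambda=C\sqrt L$. As in (12), whp
$$|\tilde a_j-a_j|\le2\lambda\mathbf 1\{a_j\neq0\}+|\beta_j|\mathbf 1\{j\in T\}.$$
Test 3 rejects if $\operatorname{dist}^2(\tilde a,B_k)>k_1$. Under the null this squared distance is whp at most $\|\beta_T\|^2\le k_1$.

Suppose it accepts. Remove the $k$ largest coordinates of $\tilde a$, and let $G$ index the $\lfloor8k_1\rfloor$ largest remaining coordinates of $a$. Then
$$\sum_{i\le8k_1}a_{(k+i)}^2\le\|a_G\|^2\le\big(\|\tilde a_G\|+2\lambda\sqrt{|G|}+\|\beta_T\|\big)^2\le Ck_1L.\tag{16}$$

### Conclusion

We have $k_1L=o(\psi(\Delta))$, and $\sum_{i\le s}\log^2(ek/i)\le Cs\log^2(ek/s)$ for $s\le k$. If all three tests accept, then outside an event of probability $o(1)$, (14)–(16) give $\operatorname{dist}^2(a,B_k)\le C\psi(\Delta)$. Equivalently, $\operatorname{dist}^2(\theta,B_k)\le C\sigma^2\psi(\Delta)/n$. ∎

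## 5. Tools for the lower bounds

For $g\in\mathbb R^p$ and a symmetric matrix $E$, let $\mathcal E(g,E)$ be the following experiment. One observes $z\sim N(g,I)$ and, independently, a matrix $W$ with $n$ independent rows $N(0,I+E)$.

**Lemma 5 (embedding).** Suppose $\|E\|\le c$ and $\|g\|^2\le cn$. A polynomial-time map, not depending on $(g,E)$, sends $\mathcal E(g,E)$ to a law close to that of a regression sample with
$$\Sigma\in\mathcal U,\qquad\sigma^2\in[\tfrac12,1],\qquad\theta=\frac{\sigma^2}{2\sqrt n}(I+E/2)^{-1}g.$$

*Proof.* Draw $Y\sim N(0,I_n)$. Whp $t=\|Y\|/\sqrt{2n}\le1$. With a fresh standard Gaussian vector $N$, put $z'=tz+\sqrt{1-t^2}\,N$. With a fresh standard Gaussian matrix $G$, put
$$X_1=Yz'^\top/\|Y\|+(I-YY^\top/\|Y\|^2)G,\qquad X=(X_1+W)/\sqrt2.$$
Given $Y$, the matrix $X_1-Yg^\top/\sqrt{2n}$ is standard Gaussian. So the rows of $X$ are $Y_i\gamma+N(0,\Gamma)$, where $\gamma=g/(2\sqrt n)$ and $\Gamma=I+E/2$.

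This is the regression model with $\Sigma=\Gamma+\gamma\gamma^\top$, $\sigma^2=(1+\gamma^\top\Gamma^{-1}\gamma)^{-1}$ and $\theta=\sigma^2\Gamma^{-1}\gamma$. ∎

The next lemma plants a mean on a set without knowing the set.

**Lemma 6 (hiding).** Fix $\delta\in(0,1)$ and put $\mu=\delta\sqrt L/8$. Let $r\le d_1\le p^{1-\delta}$ and $p/3\le d\le p$. One can sample in polynomial time a vector $z\in\mathbb R^d$ and an injection $\iota:[d_1]\to[d]$ with the following property. For every $S\subset[d_1]$ of size $r$, the law of $(\iota|_S,z)$ is close to the law in which $\iota|_S$ is uniform and, given it, $z\sim N(\mu\mathbf 1_{\iota(S)},I)$.

*Proof.* By restricting $\iota$, we may assume $d_1=\lfloor p^{1-\delta}\rfloor$. Let $\phi_\mu$ be the $N(\mu,1)$ density, and put $\pi=4d_1/d\le p^{-\delta/2}$. Write $\min(\phi_0,\pi\phi_\mu)=\tilde\pi f$, with $f$ a probability density.

The inequality $\pi\phi_\mu(t)>\phi_0(t)$ forces $t-\mu>3\sqrt L$. So $\tilde\pi\ge\pi(1-p^{-4})$, and $f$ is within $p^{-4}$ of $\phi_\mu$ in total variation.

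Choose a uniform ordered $r$-tuple $J$ of distinct positions. Draw $z_j\sim f$ at these positions and mark them. At every other position draw $z_j\sim\phi_0$, and mark it with probability $\tilde\pi f(z_j)/\phi_0(z_j)$. Whp at least $d_1$ positions are marked. Let $\iota$ be a uniform injection into the marked set.

The joint density of $J$, $z$ and the marked set is the same for all tuples $J$ inside the marked set. So, given $z$ and the marks, both $J$ and $\iota|_S$ are uniform tuples of marked positions. Hence $(\iota|_S,z)$ is close to $(J,z)$. Replacing $f$ by $\phi_\mu$ on $J$ costs at most $rp^{-4}$. ∎

We apply Lemma 6 through the following **hiding map**. Split $[p]$ into a block $A$ of size $d$ and a block $B$. The input has two independent parts:

- a vector $z_B\sim N(g_B,I)$, where $g_B=0$ unless stated otherwise;
- a matrix with $n$ rows $N(0,I+E)$, having $d_1$ *candidate* columns and the columns of $B$. The matrix $E$ involves no candidate outside an unknown set $S$ of size $r$.

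Sample $(z_A,\iota)$ by Lemma 6. Move candidate $j$ to position $\iota(j)$, and fill the rest of $A$ with fresh standard Gaussian columns.

The law of the new matrix depends on $\iota$ only through $\iota|_S$. So the output is close to $\mathcal E(\mu\mathbf 1_S+g_B,E)$, with $S$ relocated uniformly at random in $A$.

Finally, we record two standard formulas. Let $E=uv^\top+vu^\top$ be random with $\|E\|\le1/2$, where $u$ is supported on the candidates and $v$ on $B$. The $\chi^2$ divergence of the mixture law of $W$ from the standard Gaussian law satisfies
$$1+\chi^2=\mathbb E\det(I-EE')^{-n/2}=\mathbb E\big(1-\langle u,u'\rangle\langle v,v'\rangle\big)^{-n},\tag{17}$$
where primes denote an independent copy.

If $u=\mathbf 1_S/\sqrt r$ for a uniform $r$-subset $S$ of $[d_1]$, then $\langle u,u'\rangle=H/r$ with $H$ hypergeometric. For $\lambda\ge0$,
$$\mathbb Ee^{\lambda H}\le\exp\big(r^2(e^\lambda-1)/d_1\big).\tag{18}$$

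## 6. Statistical lower bounds

### 6.1 The lower bound in Theorem 3(a)

The first term is standard. Take $\Sigma=I$, $\sigma=1$ and $\theta=c\sqrt{L/n}\,\mathbf 1_S$. Let $S$ range over $e^{c'kL}$ sets of size $k$ whose pairwise symmetric differences have size at least $k/2$. The pairwise Kullback–Leibler divergences are at most $c^2kL$, so Fano's inequality applies for small $c$.

The second term is the obstruction found in [CG]. We include a short proof for $k\ge2$; for $k=1$ the first term dominates.

Take $\delta=\zeta$, $d_1=\lfloor p^{1-\zeta}\rfloor$ and $r=k-1$. Let $B$ be one coordinate, with basis vector $v$, and let $u=\mathbf 1_S/\sqrt r$ with $S$ uniform. Compare $E=0$ with $E=\rho(uv^\top+vu^\top)$, where $\rho^2=\zeta rL/(4n)$. By (17) and (18),
$$1+\chi^2\le\mathbb Ee^{\zeta LH/2}\le\exp(r^2p^{\zeta/2}/d_1)\to1.$$

The hiding map and Lemma 5 turn these into two close mixtures of regression models. In the first, $\theta$ is $k$-sparse and $\theta_B=0$. In the second, $(I+E/2)^{-1}u=(u-\rho v/2)/(1-\rho^2/4)$. So $\theta$ is $k$-sparse and $|\theta_B|\asymp\rho\mu\sqrt{r/n}\asymp kL/n$. Hence $\mathcal R_q\ge ckL/n$. ∎

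### 6.2 Proof of Theorem 4(b)

The case $\Delta\le8k$ follows from (2). By monotonicity in $\Delta$, it remains to treat $8k\le\Delta\le kL^4$ with $n\le p^{2/3-\zeta}$.

We use moment matching [LNS, CV19]. The sparse parts of our two priors will have different second moments, as in the unknown-variance sequence model of [CV19]. Here the difference is absorbed by an undetectable perturbation of $\Sigma$.

**Matching moments.** Let $\epsilon>0$ be a small constant, and define $t_0>0$ by $\Delta L^2t_0^4=\epsilon k$. Put $\ell=\lceil8L\rceil$.

Let $P$ be a polynomial of degree at most $\ell$ with $|P|\le1$ on $[-\sqrt L,\sqrt L]$. Bernstein's inequality, applied on four nested intervals, gives $|P^{(4)}|\le CL^2$ on $[-\sqrt L/2,\sqrt L/2]$. If also $P\in\operatorname{span}\{t^4,t^6,\dots\}$, then $|P(t_0)|\le CL^2t_0^4$.

By the Hahn–Banach and Riesz theorems, there is a symmetric signed measure $\nu$ on $[-\sqrt L,\sqrt L]$, of total variation at most $C\epsilon k$, with $\int P\,d\nu=(\Delta/2)P(t_0)$ for all such $P$. Put
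$$\nu_0=\nu_+,\qquad\nu_1=\nu_-+\tfrac\Delta4(\delta_{t_0}+\delta_{-t_0}),$$
and let $m_0,m_1$ be their masses. These symmetric measures have equal moments of orders $3,\dots,\ell$. Since $\Delta t_0^2=\sqrt{\epsilon k\Delta}/L\le\sqrt\epsilon\,kL$, their second moments are at most $C\sqrt\epsilon\,kL$.

Let $|B|=d'=\lceil p/2\rceil$. Choose $\varsigma_0,\varsigma_1\ge0$, one of them zero, so that the probability laws
$$\pi_i=\nu_i/d'+(1-m_i/d')N(0,\varsigma_i^2)$$
have equal second moments. Then $d'\varsigma_i^2\le C\sqrt\epsilon\,kL$.

**The priors.** Under hypothesis $i$, label each $j\in B$ independently:

- with probability $m_i/d'$, draw $w_j\sim\nu_i/m_i$ and set $\xi_j=0$;
- otherwise, set $w_j=0$ and draw $\xi_j\sim N(0,\varsigma_i^2)$.

Take $\delta=\zeta$ and $r=\lfloor k/2\rfloor$, and let $S$ be a uniform $r$-subset of $A$. Put
$$u=\frac{\mathbf 1_S}{\sqrt r},\qquad v=\frac{2\xi}{\mu\sqrt r},\qquad E=uv^\top+vu^\top,\qquad g=\mu\mathbf 1_S+w+\xi.$$
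Whp $\|\xi\|^2\le2d'\varsigma_i^2$, and then $\|E\|=\|v\|\le C\epsilon^{1/4}$. Also $\|g\|^2=o(n)$ whp, so Lemma 5 applies.

The vectors $u,w,\xi$ have disjoint supports, so $(I+E/2)(\mu\mathbf 1_S+w)=g$. The regression vector is therefore
$$\theta=\sigma^2(\mu\mathbf 1_S+w)/(2\sqrt n).$$
Under hypothesis $0$, whp $\theta\in B_k$. Under hypothesis $1$, whp $\theta\in B_{k+\Delta}$ and at least $\Delta/4$ entries of $w$ equal $\pm t_0$. In that case
$$\operatorname{dist}^2(\theta,B_k)\ge c\Delta t_0^2/n\ge c'\sigma^2\sqrt{k\Delta}/(nL).$$
It remains to show that the two mixtures of $\mathcal E(g,E)$ are close.

**Step 1: $W$ may be replaced by independent standard Gaussian noise.** Fix the hypothesis and write $\varsigma=\varsigma_i$; we may assume $\varsigma>0$. By the hiding map, it suffices to treat the experiment in which $S$ is uniform among $d_1=\lfloor p^{1-\zeta}\rfloor$ candidates and only $(z_B,W)$ is observed.

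Condition on $z_B$, $w$ and the labels. On its support, $\xi$ then has the law of $\bar\xi+\varsigma'N$, with $N$ standard Gaussian and $\varsigma'\le\varsigma$. The posterior mean has entries $\bar\xi_j=\varsigma^2z_j/(1+\varsigma^2)$, so whp $\|\bar\xi\|^2\le2d'\varsigma^4$. Restrict this posterior to $\|\xi\|^2\le2d'\varsigma^2$, which whp changes it by $o(1)$.

For two independent draws,
$$\langle\xi,\xi'\rangle=\|\bar\xi\|^2+\varsigma'\langle\bar\xi,N'\rangle+\varsigma'\langle N,\xi'\rangle.$$
Apply Gaussian tail bounds to the last two terms, conditioning on $\xi'$ for the last one. Both variances are at most $2d'\varsigma^4$. So $y=\langle v,v'\rangle$ satisfies
$$\mathbb P(y>CkL/p+t)\le Ce^{-cpt^2}\qquad(t\geq 0).$$
Integrating this bound gives, for $\lambda\ge0$,
$$\mathbb Ee^{\lambda y_+}\le\exp\big(C(\lambda kL/p+\lambda/\sqrt p+\lambda^2/p)\big).$$

Use this in (17) with $\lambda=2nH/r$, noting that $(H/r)^2\le H/r$. We get
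$$1+\chi^2\le\mathbb Ee^{\Lambda H},\qquad\Lambda=C\Big(\frac{nL}p+\frac n{k\sqrt p}+\frac{n^2}{kp}\Big).$$
Since $\sqrt p\le k\le n\le p^{2/3-\zeta}$, we have $\Lambda=o(1)$ and
$$\Lambda k^2\le C(n^3L/p+n^2/\sqrt p)=o(d_1).$$
By (18), $\chi^2\to0$.

**Step 2: the two laws of $z$ are close.** The block $z_A$ is independent of $z_B$ and has the same law under both hypotheses. The coordinates of $z_B$ are independent, with density $\pi_i*\phi_0$.

The density with $\varsigma_i=0$ is at least $\phi_0/2$. By the Hermite expansion, the $\chi^2$ divergence of the other density from it is at most
$$2\sum_{l\ge1}\frac1{l!}\Big(\int t^l\,d(\pi_0-\pi_1)\Big)^2.$$
The terms with $l\le3$ vanish. For $l\ge4$, the Gaussian part contributes at most $\max_i\varsigma_i^l\sqrt{l!}$ to the moment difference. The measures $\nu_i$ contribute nothing for $4\le l\le\ell$, and at most $L^{l/2}$ for $l>\ell$. The divergence is therefore at most
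$$C\Big(\max_i\varsigma_i^8+\sum_{l>\ell}\frac{L^l}{l!}\Big)\le C\big((kL/p)^4+p^{-8}\big)=o(1/p).$$
Hence the product laws are close. With Step 1 and Lemma 5, every test has error probabilities summing to $1-o(1)$. ∎

## 7. Computational lower bounds

**Lemma 7 (from graphs to covariances).** Let $N\le p$ and $0<\mu_0\le1/(8\sqrt L)$. There is a polynomial-time map from $n\times N$ bipartite graphs to $n\times(n+N)$ matrices with the following property.

Suppose all edges of $U\times S_0$ are present, and the others are present independently with probability $1/2$. Then the output is close to $n$ independent rows $N(0,I+E)$, where
$$E=\rho(uv^\top+vu^\top)+\rho^2uu^\top,\qquad u=\frac{\mathbf 1_{S_0}}{\sqrt{|S_0|}},\quad v=\frac{\mathbf 1_U}{\sqrt{|U|}},\quad\rho=\mu_0\sqrt{\frac{|U||S_0|}{9n}}.$$
Here $v$ lies in the first $n$ coordinates and $u$ in the last $N$. If nothing is planted, then $E=0$.

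*Proof.* The first step is the Gaussianization of [MW]. Let $f_1$ be the $N(\mu_0,1)$ density conditioned on $[-4\sqrt L,4\sqrt L]$. Then $f_0=2\phi_0-f_1$ is nonnegative, and so is a density. Replace each edge by a draw from $f_1$ and each non-edge by a draw from $f_0$. Since $(f_0+f_1)/2=\phi_0$, the resulting matrix $Q$ is close to $\mu_0\mathbf 1_U\mathbf 1_{S_0}^\top$ plus standard Gaussian noise.

Draw standard Gaussian matrices $W_1\in\mathbb R^{n\times n}$ and $G\in\mathbb R^{n\times N}$. Whp $\|W_1\|\le3\sqrt n$. Put
$$W_2=\frac{W_1Q}{3\sqrt n}+\Big(I-\frac{W_1W_1^\top}{9n}\Big)^{1/2}G.$$
Given $W_1$, this is close to $\rho W_1vu^\top$ plus standard Gaussian noise. Output $(W_1,W_2)$. ∎

For this $E$, direct multiplication gives
$$(I+E/2)^{-1}u=\frac{u-\rho v/2}{1+\rho^2/4}.\tag{19}$$

### 7.1 Proof of Theorem 3(c)

We may assume $\epsilon$ is small. Put $r=\lfloor k/2\rfloor$ and $N=\lceil k^{2+\epsilon}\rceil$. Then $n=o(N)$, $nr/N\to\infty$, and $N\le p^{1-\delta}$ for some fixed $\delta>0$.

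Take a PC instance with $N+n$ vertices and clique size $r$. Keep the bipartite graph between the first $n$ vertices and the rest. If a clique is planted, its two parts $U$ and $S_0$ satisfy whp
$$|U|\asymp n/k^{1+\epsilon},\qquad r/2\le|S_0|\le r.$$

Apply Lemma 7 with $\mu_0=1/(8\sqrt L)$, so that $\rho=o(1)$. Then apply the hiding map, with the columns of $W_2$ as candidates and those of $W_1$ as $B$. Finally apply Lemma 5. For the analysis, let $S$ be any $r$-set of candidates, chosen to contain $S_0$ if a clique is planted.

If no clique is planted, the output is close to a mixture of admissible regression models with $\theta\in B_k$ and $\theta_B=0$.

If a clique is planted, write $g=\mu\sqrt{|S_0|}\,u+\mu\mathbf 1_{S\setminus S_0}$. By (19), $\theta$ has at most $r+|U|\le k$ nonzero entries. Each entry in $U$ has magnitude of order
$$\frac{\mu\sqrt{|S_0|}\,\rho}{\sqrt{n|U|}}\asymp\frac kn.$$
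Hence $\|\theta_B\|_q\ge c\,(k/n)^{1-1/q}k^{-\epsilon/q}$, which is much larger than $n^{-\epsilon}(k/n)^{1-1/q}$.

An estimator with the latter rate would detect the clique by thresholding $\|\tilde\theta_B\|_q$. The error probabilities would sum to at most $0.2+o(1)$, contradicting PC. ∎

### 7.2 Proof of Theorem 4(c)

Put $\epsilon=\zeta/8$. Take a BPC instance with sides $n$ and $N=\lfloor n^{1+6\epsilon}\rfloor$, and planted sizes
$$s=\lfloor n^{1/2-\epsilon}\rfloor,\qquad\kappa=\lfloor n^{1/2+2\epsilon}\rfloor.$$
The hypotheses give $k\ge n^{1/2+\zeta}$ and $p\ge k\sqrt n\ge n^{1+\zeta}$. So $s,\kappa=o(k)$ and $N\le p$. Since $s\kappa/n\asymp n^\epsilon$ and $L\le2\log n$, we may choose $\mu_0$ in Lemma 7 so that $\rho$ is a small positive constant.

Next we spread each column over $m$ columns. To do so, append $m-1$ fresh standard Gaussian columns to it, and multiply on the right by an orthogonal matrix whose first row is $\mathbf 1^\top/\sqrt m$. Use $m=\lfloor k/\kappa\rfloor$ for the columns of $W_2$ and $m=\lfloor k/s\rfloor$ for those of $W_1$.

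The covariance keeps the form given in Lemma 7. Now $u$ and $v$ are normalized indicators of sets whose sizes lie in $[0.9k,k]$. Each side has at most $2kn^{1/2+4\epsilon}\le p^{1-\zeta/3}$ columns.

Apply the hiding map with $\delta=\zeta/3$, $r=\kappa\lfloor k/\kappa\rfloor$, and the columns coming from $W_2$ as candidates. Then apply Lemma 5.

If nothing is planted, $\theta$ is $k$-sparse. Otherwise, by (19), it has between $1.8k$ and $2k$ nonzero entries, each of magnitude at least $c\sqrt{L/n}$. So $\theta\in B_{k+\Delta}$ and $\operatorname{dist}^2(\theta,B_k)\ge c\sigma^2kL/n$. A polynomial-time test at this separation would contradict BPC. ∎
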